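\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Large deviations for diagonal flows]{Large deviations, uniqueness of minimizer and entropy in the cusp for diagonal flows on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a diagonalizable element acting on a non-compact quotient of a semisimple Lie group by an irreducible lattice, we establish the full level-2 Large Deviation Principle. The rate function is given explicitly by entropy and escaped mass, and Haar measure is its only minimizer. The cost of escape is computed for every group, lattice and element, as the value of a linear program on a Weyl polytope. This determines the entropy in the cusp and gives the sharp inequality between entropy and escape of mass. We deduce an equidistribution theorem for large families of orbits.
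\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal X$ be a compact metric space and $I\colon\mathcal X\to[0,\infty]$ a lower semi-continuous function. Probability measures $\{\xi_n\}_{n=1}^\infty$ on $\mathcal X$ satisfy {\it the Large Deviation Principle} (LDP) with {\it rate function} $I$ if
\[
\varliminf_{n\to\infty}\frac1n\log\xi_n(\mathcal G)\geq-\inf_{\mathcal G}I
\quad\text{and}\quad
\varlimsup_{n\to\infty}\frac1n\log\xi_n(\mathcal K)\leq-\inf_{\mathcal K}I
\]
for all open sets $\mathcal G$ and closed sets $\mathcal K$. The zeros of $I$ are called {\it minimizers}. When there is only one, $\xi_n$ concentrates near it at an exponential rate. An LDP for the empirical measures of a dynamical system is said to be of level 2. For uniformly hyperbolic systems on compact spaces such LDPs are classical \cite{Kif90,You90}.

On a non-compact space, orbits and entropy can escape to infinity. Takahasi proved the level-2 LDP for Gibbs states on countable Markov shifts \cite{Tak19}. In \cite{Tak20} he showed that the minimizer is unique if an exponent $\beta_\infty$, which measures the entropy available at infinity, is less than $1$, and he deduced equidistribution of periodic points. His main example is the Gauss map, where $\beta_\infty=1/2$, and he points to non-compact systems as the natural next problem. For general countable Markov shifts and their suspension flows, level-2 upper bounds and a level-1 LDP were recently obtained in \cite{IRV26} and \cite{IJV26} respectively.

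The Gauss map codes the geodesic flow on the modular surface. Its counterparts in higher dimension are the diagonal flows on $G/\Gamma$. These have in general a neutral direction, and their cusps are governed by a Tits building. Large deviations upper bounds for such systems are due to Khayutin \cite{Kha17} and to Kim and Mor \cite{KM26}. These bounds do not identify a rate function.

The role of $\beta_\infty$ is played here by {\it the entropy in the cusp}, the largest entropy that a sequence of invariant measures can retain while losing all its mass. It was studied for the modular surface in \cite{ELMV12}, for $\mathrm{SL}_3(\mathbb Z)$ in \cite{EK12}, for Hilbert modular spaces in \cite{Kad12}, and in real rank one in \cite{EKP15,KP17}. For flows with two eigenvalues on the space of lattices, see \cite{KKLM17} and \cite{DFSU24}. For arbitrary diagonal flows on that space, see the work of Solan \cite{Sol21} and Mor \cite{Mor}. On a general $G/\Gamma$ divergent trajectories are known to have less than full dimension \cite{GS20}, but we know of no formula for the entropy in the cusp.

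In this paper we prove the LDP for all these flows (Theorem \ref{ldp}) and compute the entropy in the cusp in every case (Theorem \ref{cusp}).

\subsection{Diagonal flows and their cusps}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors. Let $\Gamma$ be an irreducible lattice in $G$ which is not cocompact, and let $m$ be the Haar probability measure on $X=G/\Gamma$. Fix an Iwasawa decomposition $G=K\exp(\mathfrak a)N$, with minimal parabolic subgroup $P_{\min}\supset\exp(\mathfrak a)N$ and Weyl group $W$. For a parabolic subgroup $P\supset P_{\min}$, let $\rho_P\in\mathfrak a^*$ be half the sum, with multiplicities, of the roots in its unipotent radical. Put $\rho=\rho_{P_{\min}}$.

If $G$ has real rank at least $2$, then $\Gamma$ is arithmetic \cite{Mar91}. More precisely, the adjoint group of $G$ is the identity component of the real points of a $\mathbb Q$-simple group, and the image of $\Gamma$ is an arithmetic subgroup. We choose the Iwasawa decomposition so that $\mathfrak a$ contains the Lie algebra $\mathfrak s$ of a maximal $\mathbb Q$-split torus, and $P_{\min}$ lies in a minimal rational parabolic subgroup $P_0$. Let $P_1,\ldots,P_l$ be the maximal proper rational parabolic subgroups containing $P_0$. If $G$ has real rank one, we put $l=1$ and choose $P_1=P_{\min}$ to be the stabilizer of a cusp.

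Let $\alpha\neq0$ lie in the closed positive chamber of $\mathfrak a$, and let $a=\exp\alpha$ act on $X$ by left multiplication. Up to conjugacy, this covers the time-one map of every non-trivial $\mathbb R$-diagonalizable flow. Let $U$ be the subgroup whose Lie algebra is the sum of the positive eigenspaces of $\operatorname{ad}\alpha$.

We extend $a$ to the one-point compactification $\overline X=X\cup\{\infty\}$. Let $\mathcal M$ be the space of Borel probability measures on $\overline X$ with the weak*-topology, and $\mathcal M(a)$ the set of its invariant elements. The entropy of $\mu\in\mathcal M(a)$ is denoted by $h(\mu)$. Thus $h(m)=2\rho(\alpha)$ and $h(\delta_\infty)=0$. With $\Pi=\conv(W\alpha)$, define
\begin{equation}\label{hinf}
h_\infty=\rho(\alpha)+\max\left\{\rho(Y)\colon Y\in\Pi,\ \rho_{P_i}(Y)=0\text{ for some }1\leq i\leq l\right\},
\end{equation}
and put $\tau=h(m)-h_\infty\geq0$.

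\subsection{The LDP and uniqueness of minimizer}
For $x\in X$ write $\delta_x^n=\frac1n\sum_{j=0}^{n-1}\delta_{a^jx}$. Define $I\colon\mathcal M\to[0,\infty]$ by
\[
I(\mu)=\begin{cases}h(m)-h(\mu)-h_\infty\,\mu(\{\infty\})&\text{if }\mu\in\mathcal M(a);\\ \infty&\text{otherwise.}\end{cases}
\]
If $\mu=\theta\nu+(1-\theta)\delta_\infty$ with $\nu$ an invariant probability measure on $X$, then
\begin{equation}\label{split}
I(\mu)=\theta\left(h(m)-h(\nu)\right)+(1-\theta)\tau.
\end{equation}

\begin{theorem}\label{ldp}
The distributions of $x\mapsto\delta_x^n$ under $m$ satisfy the LDP with the rate function $I$. So do the distributions of $u\mapsto\delta_{ux_0}^n$, where $x_0\in X$ is arbitrary and $u$ is uniformly distributed in a non-empty bounded open subset of $U$. Moreover $0<\tau\leq h(m)/2$, and $m$ is the unique minimizer of $I$.
\end{theorem}

By the contraction principle \cite{DZ98}, the Birkhoff averages of every continuous function on $\overline X$ satisfy an LDP whose rate function vanishes only at the mean.

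\subsection{Escape of mass and equidistribution}
The next theorem shows that $h_\infty$ is the entropy in the cusp. It also shows that $I$ is obtained from entropy by the same semi-continuous regularization as the rate function in \cite{Tak19,Tak20}.

\begin{theorem}\label{cusp}
Let $\mu\in\mathcal M(a)$.
\begin{itemize}
\item[(a)] If invariant probability measures $\nu_k$ on $X$ converge to $\mu$ in $\mathcal M$, then
\[\varlimsup_{k\to\infty}h(\nu_k)\leq h(\mu)+h_\infty\,\mu(\{\infty\}).\]
\item[(b)] There are ergodic measures $\nu_k$ with compact supports in $X$ such that $\nu_k\to\mu$ and $h(\nu_k)\to h(\mu)+h_\infty\,\mu(\{\infty\})$.
\end{itemize}
\end{theorem}

Let $B(r)$ be the open $r$-ball about the identity for a right-invariant Riemannian metric on $G$, and put
\[B_n(r)=\{g\in G\colon a^jga^{-j}\in B(r)\text{ for }0\leq j\leq n\}.\]
A set $E\subset X$ is {\it $(n,r)$-separated} if $y\notin B_n(r)x$ for all distinct $x,y\in E$.

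\begin{theorem}\label{equi}
Let $Q\subset X$ be compact, $r>0$ and $\epsilon\geq0$. Let $E_n\subset Q$ be $(n,r)$-separated sets with $\varliminf_{n}\frac1n\log\#E_n\geq h(m)-\epsilon$. Then every accumulation point $\mu$ of
\[\frac1{\#E_n}\sum_{x\in E_n}\delta_x^n\]
satisfies $I(\mu)\leq\epsilon$, and hence $\mu(X)\geq1-\epsilon/\tau$. If $\epsilon=0$, these measures converge to $m$.
\end{theorem}

This applies in particular to separated families of periodic points.

\subsection{Examples}
In the following cases \eqref{hinf} has a closed form.

\begin{prop}\label{examples}
\begin{itemize}
\item[(a)] If $l=1$ and $P_1=P_{\min}$, as in real rank one and for Hilbert modular spaces, then $h_\infty=h(m)/2$.
\item[(b)] If $\Gamma$ is arithmetic and its rational root system is neither $A_l$ $(l\geq2)$ nor $E_6$, then
\[\tau=\frac12\min_{1\leq i\leq l}\min_{w\in W}\sum_\beta|\beta(w\alpha)|,\]
where $\beta$ runs, with multiplicity, over the roots in the unipotent radical of $P_i$.
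\item[(c)] If $X=\mathrm{SL}_d(\mathbb R)/\mathrm{SL}_d(\mathbb Z)$ and $\alpha=\operatorname{diag}(\alpha_1,\ldots,\alpha_d)$, then
$\tau=\sum_{i}\max\{\alpha_i,0\}$.
\end{itemize}
\end{prop}

For the modular surface we get $h_\infty/h(m)=1/2$, the value of $\beta_\infty$ for the Gauss map. The values in (a) and (c) agree with the works cited above, and we do not claim them as new.

We give one application to Diophantine approximation. Let $d=j+k$ and $a=\operatorname{diag}(e^kI_j,e^{-j}I_k)$. Then $U$ consists of the matrices $u_A=\left(\begin{smallmatrix}I_j&A\\0&I_k\end{smallmatrix}\right)$. For $\theta\in(0,1)$, let $D_n(\epsilon)$ be the set of $A\in(0,1)^{jk}$ such that $a^tu_A\mathbb Z^d$ contains a non-zero vector of length at most $\epsilon$ for at least $\theta n$ integers $t\in[0,n)$.

\begin{cor}\label{dioph}
Both $\varliminf_n\frac1n\log\operatorname{Leb}D_n(\epsilon)$ and $\varlimsup_n\frac1n\log\operatorname{Leb}D_n(\epsilon)$ tend to $-\theta jk$ as $\epsilon\to0$.
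\end{cor}

The upper bound here is essentially that of \cite{KKLM17}. The corollary shows that it is exact.

\section{Proofs of the main results}
The letters $C,c$ denote positive constants which may change from line to line. They depend only on $G,\Gamma,\alpha$ and on any parameters shown as subscripts. Everything we need about the cusps is contained in two theorems.

\begin{theorem}\label{margulis}
There is $C$ with the following property. For every integer $q\geq1$ and every compact set $Q\subset X$, there is a proper, continuous, $m$-integrable function $F\colon X\to[1,\infty)$ such that $F=1$ on $Q$, $F(gx)\leq e^{C\dist(g,e)}F(x)$ for all $g\in G$ and $x\in X$, and
\[\int_KF(a^qkx)\,dk\leq1+Cq^Ce^{-\tau q}F(x)\quad\text{for all }x\in X.\]
\end{theorem}

\begin{theorem}\label{excursion}
For every compact set $Q_0\subset X$ there are a compact set $Q\subset X$ and $c_{Q_0}>0$ such that for all $n\geq1$,
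\[m\{x\in Q\cap a^{-n}Q\colon a^jx\notin Q_0\text{ for }0\leq j\leq n\}\geq c_{Q_0}e^{-\tau n}.\]
\end{theorem}

Functions as in Theorem \ref{margulis} go back to Eskin, Margulis and Mozes \cite{EMM98}; see also \cite{BQ12,KKLM17}. What is new is the optimal exponent for a general $G/\Gamma$. We first derive the results of the introduction from these two theorems.

\subsection{Bowen balls}
Let $V$ be the connected subgroup whose Lie algebra is the sum of the non-positive eigenspaces of $\operatorname{ad}\alpha$. The choice of metric on $G$ does not affect Theorem \ref{equi}, so we take the eigenspaces to be orthogonal. Let $U(r),V(r)\subset B(r)$ be the balls for the induced right-invariant metrics on $U$ and $V$, and write $|\cdot|$ for Haar measure on $U$. For some $\sig\in(0,1)$,
\begin{equation}\label{contract}
aV(r)a^{-1}\subset V(r),\quad a^{-1}U(r)a\subset U(\sigma r),\quad |a^{-n}U(r)a^n|=e^{-nh(m)}|U(r)|.
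\end{equation}
For small $r$, the ball $B(r)$ lies in both $V(Cr)U(Cr)$ and $U(Cr)V(Cr)$, and these decompositions are unique. It follows that
\[V(r/2)\,a^{-n}U(r/2)a^n\subset B_n(r)\subset V(Cr)\,a^{-n}U(Cr)a^n.\]
So the Haar measure of $B_n(r)$ lies between $c_re^{-nh(m)}$ and $C_re^{-nh(m)}$. The sets $B_n(r)$ are symmetric, and $B_n(r)B_n(s)\subset B_n(r+s)$.

We give $\mathcal M$ the bounded Lipschitz metric for some metric on $\overline X$. Since $G$ acts continuously on $\overline X$, for every $\delta>0$ there is $r>0$ such that
\begin{equation}\label{close}
y\in B_n(r)x\quad\text{implies}\quad\dist(\delta_x^n,\delta_y^n)<\delta.
\end{equation}

We use the following result \cite{MT94,EL10}: every invariant probability measure $\nu$ on $X$ satisfies $h(\nu)\leq h(m)$, with equality only if $\nu$ is $U$-invariant.

\subsection{The upper bound}
\begin{prop}\label{upper}
If $\mu\in\mathcal M$ and $t<I(\mu)$, then $\mu$ has an open neighborhood $\mathcal G$ such that
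$\varlimsup_{n}\frac1n\log m\{x\colon\delta_x^n\in\mathcal G\}\leq-t$.
\end{prop}

\begin{proof}
If $\mu$ is not invariant, it has a neighborhood containing no $\delta_x^n$ with $n$ large. So let $\mu=\theta\nu+(1-\theta)\delta_\infty$ as in \eqref{split}. We build a test function in the manner of Donsker and Varadhan, and count Bowen balls as in \cite{ELMV12}.

\smallskip
\noindent{\it Step 1: a partition.}
Put $\Lambda=\|\operatorname{Ad}a\|$. There is $D\geq1$ such that, for all $r\leq1$, every subset of $G$ of diameter at most $\Lambda r$ is a union of $D$ sets of diameter at most $r$.

Fix $\epsilon>0$. Take a neighborhood $A_0$ of $\infty$ with $\nu(A_0)<\epsilon$ and $\nu(\partial A_0)=0$, and let $Q$ be the closure of $X\setminus A_0$. Take $r>0$ so small that $g\mapsto gx$ is injective on $B(2\Lambda r)$ for all $x\in Q$, and $U\cap B(2r)\subset U(1)$. Complete $A_0$ to a finite partition $\mathscr A$ with $\nu$-null boundaries, whose other elements have diameter less than $r$.

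For $q\geq1$ put $\mathscr A^q=\bigvee_{j=0}^{q-1}a^{-j}\mathscr A$ and $U_q=a^{-q}U(1)a^q$. For $A\in\mathscr A^q$ let $b(A)$ be the number of $j\in[0,q)$ with $a^jA\subset A_0$, and let $A^o$ be its interior. We claim that for all $x\in X$,
\begin{equation}\label{atom}
|\{u\in U(2)\colon ux\in U_qA^o\}|\leq C_rD^{b(A)}e^{-qh(m)}.
\end{equation}
Call $S\subset U$ {\it $j$-small} if $a^jSa^{-j}$ has diameter at most $r$ in $G$. The set $\{u\in U(3)\colon ux\in A\}$ is a union of $C_r$ sets which are $0$-small. Let $S$ be a $j$-small subset of it. Then $a^{j+1}Sa^{-j-1}$ has diameter at most $\Lambda r$, so $S$ is a union of $D$ sets which are $(j+1)$-small. If $j+1<q$ and $a^{j+1}A\not\subset A_0$, then $a^{j+1}Sx$ is a subset of $Q$ of diameter less than $r$. In that case injectivity shows that $S$ itself is $(j+1)$-small. We thus obtain a cover by $C_rD^{b(A)+1}$ sets which are $q$-small. Each such set $S$ satisfies $|U_qS|\leq|U(2)|e^{-qh(m)}$, and \eqref{atom} follows.

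\smallskip
\noindent{\it Step 2: a test function.}
Apply Theorem \ref{margulis} to $q$ and a compact set containing $Q$ and $a^qU(1)Q$. By \eqref{contract} and the regularity of $F$,
\[\int_{U(2)}F(a^qux)\,du\leq C\int_{V(1)}\int_{U(2)}F(a^qvux)\,du\,dv\leq C\int_{KB(3)}F(a^qgx)\,dg.\]
The set $KB(3)$ is left $K$-invariant. Averaging over $K$ therefore gives
\begin{equation}\label{Uav}
\int_{U(2)}F(a^qux)\,du\leq C+Cq^Ce^{-\tau q}F(x).
\end{equation}

The set $O=\{F>e^{\tau q}\}\cup\{\infty\}$ is open in $\overline X$ and disjoint from $Q$. For $A\in\mathscr A^q$ with $A\not\subset A_0$ put $p_A=\nu(A)e^{qh(m)}D^{-b(A)}$. Define
\[\Psi=\tau q\,1_O+\sum_{A\not\subset A_0}\max\{0,\log p_A\}\,1_{A^o}.\]
This function is bounded, non-negative and lower semi-continuous on $\overline X$. Since $\sum_A\nu(A)b(A)=q\nu(A_0)$, we have
\begin{equation}\label{intPsi}
\frac1q\int\Psi\,d\mu\geq\theta\left((1-\epsilon)h(m)-\frac1qH_\nu(\mathscr A^q)-\epsilon\log D\right)+(1-\theta)\tau.
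\end{equation}

Put $\Psi^*(y)=\sup_{U_qy}\Psi$. Then
\[e^{\Psi^*}\leq1+\sum_{A\not\subset A_0}p_A1_{U_qA^o}+e^{\tau q}1_{U_qO}.\]
We claim that
\begin{equation}\label{onestep}
\frac1{|U(1)|}\int_{U(2)}e^{\Psi^*(ux)}F(a^qux)\,du\leq R\,F(x),\quad\text{where }R=C_rq^C\geq1.
\end{equation}
The first of the three terms is handled by \eqref{Uav}. For the second, note that $F\circ a^q=1$ on each $U_qA^o$, so by \eqref{atom} it contributes at most $C_r\sum_A\nu(A)\leq C_r$. The third contributes nothing unless $F(x)\geq ce^{\tau q}$, and then \eqref{Uav} bounds its contribution by $Cq^CF(x)$.

\smallskip
\noindent{\it Step 3: iteration.}
Let $Z_k(x)$ be the mean of $\exp\sum_{j=0}^{k-1}\Psi(a^{jq}ux)$ over $u\in U(1)$. Every function $f\geq0$ on $U$ satisfies
\[\int_{U(1)}f(u)\,du\leq\int_{U(2)}\frac1{|U_q|}\int_{U_q}f(wu)\,dw\,du.\]
Since $a^qU_qa^{-q}=U(1)$, this gives
\[Z_{k+1}(x)\leq\frac1{|U(1)|}\int_{U(2)}e^{\Psi^*(ux)}Z_k(a^qux)\,du.\]
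By \eqref{onestep} and induction, $Z_k\leq R^kF$. Now $m$ is invariant under $U$ and $a$, so H\"older's inequality yields
\[\int\exp\Big(\frac1q\sum_{j=0}^{kq-1}\Psi\circ a^j\Big)dm\leq\int\exp\Big(\sum_{j=0}^{k-1}\Psi\circ a^{jq}\Big)dm\leq R^k\int F\,dm.\]
The set $\mathcal G=\{\mu'\colon\int\Psi\,d\mu'>\int\Psi\,d\mu-1\}$ is an open neighborhood of $\mu$. By Chebyshev's inequality,
\[\varlimsup_{n\to\infty}\frac1n\log m\{x\colon\delta_x^n\in\mathcal G\}\leq-\frac1q\int\Psi\,d\mu+\frac{1+\log R}q.\]
We have $\lim_qH_\nu(\mathscr A^q)/q\leq h(\nu)$. By \eqref{intPsi} and \eqref{split}, the right side is less than $-t$ if we choose first $\epsilon$ small and then $q$ large.
\end{proof}

\subsection{Gluing orbits}
The argument in this subsection follows the pattern of \cite{EKW94}.

\begin{lemma}\label{glue}
For every compact set $Q\subset X$ and every $r>0$ there is $L\geq1$ with the following property. Let $x_0\in Q$, and let $(x_i,n_i)_{i\geq1}$ be a finite or infinite sequence with $x_i\in Q\cap a^{-n_i}Q$. Put $t_i=iL+n_1+\cdots+n_{i-1}$. Then some $y\in U(r)x_0$ satisfies $a^{t_i}y\in B_{n_i}(r)x_i$ for all $i\geq1$.
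\end{lemma}

\begin{proof}
Let $Q'$ be the closure of $B(1)Q$, and let $s>0$ be small. The map $a$ is mixing by the Howe--Moore theorem. By compactness there is $L$ such that $a^LB(s)z$ meets $B(s)x$ for all $z,x\in Q'$.

Write the element of $B(s)$ acting on $z$ as $vu$ with $v\in V(Cs)$ and $u\in U(Cs)$. By \eqref{contract} we get $a^Luz\in B(Cs)x$, and so $a^Luz=u'v'x$ with $u'\in U(Cs)$ and $v'\in V(Cs)$. Replace $u$ by $a^{-L}(u')^{-1}a^Lu$. This shows that, with $s'=Cs$,
\[a^LU(s')z\cap V(s')x\neq\emptyset\quad\text{for all }z,x\in Q'.\]

Put $y_0=x_0$ and $t_0=n_0=0$. Given $y_i$ with $z_i=a^{t_i+n_i}y_i\in Q'$, choose $u_i\in U(s')$ with $a^Lu_iz_i\in V(s')x_{i+1}$, and put $y_{i+1}=a^{-t_i-n_i}u_iz_i$. Then $z_{i+1}\in V(s')Q\subset Q'$, so the construction continues. By \eqref{contract} the corrections are summable. The last point, or the limit, is $y=w_iy_i$, where $a^{t_i+n_i}w_ia^{-t_i-n_i}\in U(2s'/(1-\sigma))$ for each $i$. This point has the required properties if $s$ is small enough.
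\end{proof}

Suppose that $y$ and $y'$ are obtained from Lemma \ref{glue} with precision $r/4$ and the same lengths $n_i$. If $y'\in B_n(r/4)y$ with $n\geq t_i+n_i$, then $x_i'\in B_{n_i}(r)x_i$. Thus {\it gluing preserves separation}, with $r$ replaced by $r/4$.

\begin{prop}\label{count}
Let $\mu\in\mathcal M(a)$ and $\delta>0$. There are a compact set $Q\subset X$ and $r>0$ such that, for all large $n$, some $(n,r)$-separated set $E_n\subset Q\cap a^{-n}Q$ satisfies
\[\#E_n\geq e^{n(h(m)-I(\mu)-\delta)}\quad\text{and}\quad\dist(\delta_x^n,\mu)<\delta\text{ for all }x\in E_n.\]
The same sets work for every smaller $r$.
\end{prop}

\begin{proof}
First let $\mu$ be ergodic with $\mu(X)=1$, and take $Q$ with $\mu(Q)>0.9$. For large $n$, the set of $x\in Q\cap a^{-n}Q$ with $\dist(\delta_x^n,\mu)<\delta$ has measure greater than $1/2$. We apply Katok's entropy formula \cite[Theorem 1.1]{Kat80} on $\overline X$. It provides $e^{n(h(\mu)-\delta)}$ points of this set that are separated in the Bowen metric of $\overline X$, at a scale independent of $n$. They are $(n,r)$-separated if $r$ is small.

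Next let $\mu=\delta_\infty$. Apply Theorem \ref{excursion} with $Q_0$ large, and let $E_n$ be a maximal $(n,r)$-separated subset of the set in that theorem. The sets $B_n(r)x$ with $x\in E_n$ cover it. Hence $\#E_n\geq c_{Q_0,r}e^{n(h(m)-\tau)}$, as required.

In general, the ergodic decomposition provides a finite convex combination $\sum_{i=1}^kc_i\mu_i$ of measures of these two kinds which is close to $\mu$, and for which $\sum c_iI(\mu_i)$ is close to $I(\mu)$. Take the sets just constructed for the $\mu_i$, with a common $Q$, a common small $r$, and lengths $n_i=c_in+O(1)$ satisfying $kL+\sum n_i=n$. Glue one point from each set, in all possible ways, with precision $r/4$. The resulting points are $(n,r/4)$-separated. They lie in $B(r)Q$ at times $0$ and $n$. By \eqref{close} their empirical measures are close to $\mu$.
\end{proof}

\subsection*{Proof of Theorem \ref{ldp}}
Let $x_0\in X$, let $\Omega\subset U$ be non-empty, bounded and open, and let $\delta>0$. For small $r$, the map $(v,u)\mapsto vux_0$ sends the product measure on $V(r)\times\Omega$ to a measure bounded by a multiple of $m$. By \eqref{close}, every Borel set $\mathcal B\subset\mathcal M$ satisfies
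\begin{equation}\label{compare}
|\{u\in\Omega\colon\delta_{ux_0}^n\in\mathcal B\}|\leq C_{\Omega,x_0,\delta}\,m\{y\colon\dist(\delta_y^n,\mathcal B)<\delta\}.
\end{equation}
So Proposition \ref{upper} holds for the measure on $\Omega$ as well, after shrinking $\mathcal G$. Since $\mathcal M$ is compact, the upper bound for closed sets follows in both cases.

We prove the lower bound on $\Omega$; by \eqref{compare} it implies the lower bound for $m$. After changing $x_0$ we may assume $U(r)\subset\Omega$. Let $\mu\in\mathcal M(a)$, and take $E_n$ from Proposition \ref{count}, with $r$ small and $x_0\in Q$. For each $x\in E_n$, Lemma \ref{glue} gives $u_x\in U(r/4)$ with $a^Lu_xx_0\in B_n(r/4)x$. The sets
\[a^{-n-L}U(r/8)a^{n+L}u_x\subset\Omega\quad(x\in E_n)\]
are disjoint, because gluing preserves separation. Each has measure $c_{r,L}e^{-nh(m)}$. For large $n$, every $u$ in them satisfies $\dist(\delta^n_{ux_0},\mu)<3\delta$. Therefore
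\[\varliminf_{n\to\infty}\frac1n\log|\{u\in\Omega\colon\dist(\delta_{ux_0}^n,\mu)<3\delta\}|\geq-I(\mu)-\delta.\]
As $\delta$ is arbitrary, the lower bound follows. Applying it to the neighborhood $\mathcal G$ in Proposition \ref{upper} gives $\inf_{\mathcal G}I\geq t$. Hence $I$ is lower semi-continuous.

Since $0\in\Pi$, we have $h_\infty\geq\rho(\alpha)$, that is, $\tau\leq h(m)/2$. By irreducibility no simple factor of $G$ lies in $P_i$. So $\rho_{P_i}$ is dominant and non-zero on every simple factor, which gives $\rho_{P_i}(\alpha)>0$. The regular form $\rho$ attains its maximum on $\Pi$ only at $\alpha$. Hence $\tau>0$.

Finally, let $I(\mu)=0$. By \eqref{split} we have $\mu(X)=1$ and $h(\mu)=h(m)$. The result of \cite{MT94,EL10}, applied to $a$ and $a^{-1}$, shows that $\mu$ is invariant under $U$ and its opposite. These generate a non-trivial connected normal subgroup $G'$. The lift of $\mu$ to $G$ is then right invariant under $G'\Gamma$, which is dense by irreducibility. Thus $\mu=m$.
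\qed

\subsection*{Proof of Theorem \ref{cusp}}
Part (a) is the lower semi-continuity of $I$.

For (b), take $E_n$ from Proposition \ref{count}, with $r$ small and $n$ much larger than the gluing time $L$. Glue all infinite sequences of points of $E_n$ with precision $r/4$. Let $X'$ be the closure of the union of the resulting forward orbits. It is a compact forward invariant subset of $X$.

Sequences which differ in their first $k$ terms give $(k(n+L),r/4)$-separated points. Below the injectivity radius of $X'$, this implies separation in the usual Bowen metric. Hence the topological entropy of $X'$ is at least $(n+L)^{-1}\log\#E_n$. All sufficiently long empirical measures on $X'$ are within $3\delta$ of $\mu$, and therefore so are all invariant measures on $X'$. The variational principle gives an ergodic measure on $X'$ with entropy at least $h(m)-I(\mu)-2\delta$. Now let $\delta\to0$ and use (a).
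\qed

\subsection*{Proof of Theorem \ref{equi}}
The function $I$ is affine on $\mathcal M(a)$, so $\mathcal K=\{I\leq\epsilon\}$ is compact and convex. Let $\delta>0$. Decrease $r$ so that \eqref{close} holds and $r$ is below the injectivity radius on $Q$. The sets $B_n(r/2)x$, $x\in E_n$, are disjoint and have measure at least $c_re^{-nh(m)}$. Hence
\[\#\{x\in E_n\colon\dist(\delta_x^n,\mathcal K)\geq2\delta\}\leq C_re^{nh(m)}m\{y\colon\dist(\delta_y^n,\mathcal K)\geq\delta\}.\]
The infimum of $I$ on $\{\dist(\cdot,\mathcal K)\geq\delta\}$ exceeds $\epsilon$. By Theorem \ref{ldp}, the left side is an exponentially small fraction of $\#E_n$. So every accumulation point lies in $\mathcal K$. The remaining assertions follow from \eqref{split} and the uniqueness of minimizer.
\qed

\subsection*{Proof of Corollary \ref{dioph}}
Proposition \ref{examples}(c), proved at the end of the paper, gives $\tau=jk$. Let $O_\epsilon$ consist of $\infty$ and the lattices having a non-zero vector of length at most $\epsilon$. By Mahler's criterion these are closed neighborhoods shrinking to $\infty$. The compact sets $\{\mu\colon\mu(O_\epsilon)\geq\theta\}$ decrease to $\{\mu\colon\mu(\{\infty\})\geq\theta\}$, so the infima of $I$ over them tend to $\theta\tau$. Their interiors contain $\theta'\delta_\infty+(1-\theta')m$ for every $\theta'\in(\theta,1]$. Now apply Theorem \ref{ldp}.
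\qed

\subsection{Preliminaries on spherical functions}
It remains to prove Theorems \ref{margulis} and \ref{excursion}, and Proposition \ref{examples}. Both theorems pass to finite covers of $X$, so from now on $G$ has trivial center.

Define $H(g)\in\mathfrak a$ by $g\in K\exp(H(g))N$. Then $|H(g'g)-H(g)|\leq C\dist(g',e)$. For $\lambda\in\mathfrak a^*$ put
\[\varphi_\lambda(g)=\int_Ke^{(\lambda-\rho)(H(gk))}dk.\]
We use three classical facts \cite{Hel84,Kna86}. First, $\varphi_{w\lambda}=\varphi_\lambda$ for $w\in W$. Second, $H(a^qk)\in q\Pi$. Third, $\varphi_0(a^q)\leq Cq^Ce^{-q\rho(\alpha)}$. The last two give
\begin{equation}\label{sph}
\varphi_\lambda(a^q)\leq Cq^C\exp\left(q\max_\Pi\lambda-q\rho(\alpha)\right).
\end{equation}

\begin{lemma}\label{edge}
If $Y$ lies on an edge of $\Pi$, then for all $n\geq1$ the set
\[\{k\in K\colon|H(a^nk)-nY|\leq C\}\]
has measure at least $ce^{-n(\rho(\alpha)-\rho(Y))}$.
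\end{lemma}

\begin{proof}
Let $\mathcal A_n$ be the image of the measure $e^{-\rho(H(a^nk))}dk$ under $k\mapsto H(a^nk)$. Its Laplace transform is $\lambda\mapsto\varphi_\lambda(a^n)$, so it is $W$-invariant. The lemma is equivalent to saying that the $C$-ball about $nY$ has $\mathcal A_n$-measure at least $ce^{-n\rho(\alpha)}$. We may therefore replace $Y$ by a $W$-conjugate. Every edge of $\Pi$ is conjugate to $[\alpha,s_\beta\alpha]$ for a simple root $\beta$. So let $Y=(1-t)\alpha+ts_\beta\alpha$ with $t\in[0,1]$.

Let $N^\beta$ be the unipotent group with roots $\beta$ and $2\beta$. Let $\bar N_\beta$ be the unipotent group with the negative roots not proportional to $\beta$. Let $\dot s\in K$ represent $s_\beta$. The map $(\bar n,u)\mapsto\bar nu\dot sP_{\min}$ is a chart of $G/P_{\min}$ defined on $\bar N_\beta\times N^\beta$.

Let $\bar n$ range over a fixed bounded open set. Let $u=a^{-tn}u_0a^{tn}$, where $u_0$ ranges over a fixed bounded open subset of $N^\beta$ whose closure misses the identity. The corresponding subset of $G/P_{\min}$ has measure comparable to
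\[e^{-tn(m_\beta+2m_{2\beta})\beta(\alpha)}=e^{-n(\rho(\alpha)-\rho(Y))},\]
where $m_\beta,m_{2\beta}$ are the multiplicities. Moreover,
\[a^n\bar nu\dot s=(a^n\bar na^{-n})\,a^{(1-t)n}u_0\dot s\,\exp(tn\,s_\beta\alpha).\]
The first factor is bounded. By the Bruhat decomposition in rank one, $u_0\dot s$ stays in a compact subset of the open cell $\bar NP_{\min}$, where $\bar N$ is opposite to $N$. Hence $H(a^{(1-t)n}u_0\dot s)=(1-t)n\alpha+O(1)$, and so $H(a^n\bar nu\dot s)=nY+O(1)$. The elements $\bar nu\dot s$ are bounded, so replacing them by their $K$-components changes this by $O(1)$ only.
\end{proof}

Let $\mathfrak n_i$ be the Lie algebra of the unipotent radical of $P_i$. Let $v_i$ span its top exterior power inside $\bigwedge\mathfrak g$, and take $v_i$ rational in higher rank. The stabilizer of the line through $v_i$ is $P_i$. We use a $K$-invariant Euclidean norm for which $\mathfrak a$ acts by symmetric operators, scaled so that
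\begin{equation}\label{norm}
\|gv_i\|=e^{2\rho_{P_i}(H(g))}.
\end{equation}
The orbit $\Gamma v_i$ is closed and discrete, and $\Gamma$ meets the stabilizer of $v_i$ in a lattice. See \cite{Bor69} for arithmetic groups and \cite{GR70} for real rank one.

\subsection*{Proof of Theorem \ref{excursion}}
The maximum in \eqref{hinf} is attained, for some $i$, at a vertex $Y$ of the polytope $\Pi\cap\ker\rho_{P_i}$. Such a vertex lies on an edge of $\Pi$, and $\rho(\alpha)-\rho(Y)=\tau$. Write $v=v_i$. By Lemma \ref{edge} and \eqref{norm}, there is $C_1$ such that $C_1^{-1}\leq\|a^nkv\|\leq C_1$ for all $k$ in a set $K_n\subset K$ of measure at least $ce^{-\tau n}$.

For $\epsilon>0$ put $\mathcal R_n=\{tkv\colon\epsilon\leq t\leq2\epsilon,\ k\in K_n\}$. Its measure, for the $G$-invariant measure on the cone $Gv$, is at least $c_\epsilon e^{-\tau n}$. The function $j\mapsto\|a^jw\|^2$ is convex for every vector $w$. So $gv\in\mathcal R_n$ implies $\|a^jgv\|\leq2C_1\epsilon$ for $0\leq j\leq n$. Since $\Gamma v$ is closed and discrete, for small $\epsilon$ this forces $a^jg\Gamma\notin Q_0$ for these $j$.

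Let $G_v$ be the stabilizer of $v$. The space $X'=G/(\Gamma\cap G_v)$ fibers equivariantly over $Gv$, and its fibers carry probability measures which are preserved by $G$. Choose a compact set $Q'\subset X'$ that has measure at least $2/3$ in every fiber over the compact set $\{w\in Gv\colon\epsilon/C_1\leq\|w\|\leq2C_1\epsilon\}$. In each fiber over $\mathcal R_n$, the set $Q'\cap a^{-n}Q'$ then has measure at least $1/3$. The covering $X'\to X$ preserves measure locally and has bounded multiplicity on $Q'$. So the image $Q$ of $Q'$ has the required property.
\qed

\subsection{Preliminaries on reduction theory}
In this subsection $G$ has real rank at least $2$. References are \cite{Bor69,BT65}.

The Killing form identifies $\mathfrak s^*$ with a subspace of $\mathfrak a^*$, which contains $\rho_P$ for every rational $P\supset P_0$. Put $\rho_0=\rho_{P_0}$. The rational root system is irreducible. Let $W_{\mathbb Q}$ be its Weyl group, $\beta_1,\ldots,\beta_l$ its simple roots, and $\varpi_1,\ldots,\varpi_l$ the basis dual to the simple coroots. We number them so that $2\rho_{P_i}=\kappa_i\varpi_i$ with $\kappa_i>0$.

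Let $\eta(g)$ be the orthogonal projection of $-H(g)$ to $\mathfrak s$. There is a finite set $\Xi\subset G$ of rational elements such that $G=\mathfrak S\Xi\Gamma$, where
\[\mathfrak S=K\,\{\exp(-Y)\colon Y\in\mathfrak s,\ \beta_i(Y)\geq-c_0\text{ for all }i\}\,\Omega_0\]
is a Siegel set. Here $\Omega_0$ is a compact subset of $P_0$ on which all rational characters have modulus one. If $g=k\exp(-Y)\omega\in\mathfrak S$, then $\eta(g)=Y$ and $\exp(-Y)\omega\exp(Y)$ is bounded. The image under $\eta$ of Haar measure on $\mathfrak S$ is at most $Ce^{-2\rho_0(Y)}dY$.

\begin{lemma}\label{reduction}
Let $g\in\mathfrak S$ and $\gamma\in\Xi\Gamma\Xi^{-1}$. Then $\varpi_i(\eta(g\gamma))\leq\varpi_i(\eta(g))+C$. If $\gamma\notin P_i$, then
\[\varpi_i(\eta(g\gamma))\leq\varpi_i(\eta(g))-\beta_i(\eta(g))/\kappa_i+C.\]
\end{lemma}

\begin{proof}
Put $Y=\eta(g)$. Then $\|g\gamma v_i\|\geq c\|\exp(-Y)\gamma v_i\|$. The vectors $\gamma v_i$ are rational with bounded denominators, so their non-zero $\mathfrak s$-weight components have norm at least $c$. Hence $\|g\gamma v_i\|\geq ce^{-\chi(Y)}$ for every weight $\chi$ occurring in $\gamma v_i$.

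The span of $Gv_i$ is generated from $v_i$ by the nilpotent algebra opposite to $\mathfrak n_i$. So $\chi=\kappa_i\varpi_i-\sum_jn_j\beta_j$ with $n_j\geq0$, and $n_i\geq1$ except on the line through $v_i$. If $\gamma\notin P_i$, then $\gamma v_i$ is not on that line. Both inequalities now follow from \eqref{norm} and $\beta_j(Y)\geq-c_0$.
\end{proof}

Let $\mathcal J$ be a collection of subsets of $\{1,\ldots,l\}$ containing the empty set and all singletons. For $J\in\mathcal J$ let $\phi_J$ be a linear combination of $\{\varpi_i\}_{i\in J}$ with positive coefficients; in particular $\phi_\emptyset=0$. We call $\{\phi_J\}_{J\in\mathcal J}$ {\it admissible} if:
\begin{itemize}
\item[(A1)] each $2\rho_0-\phi_J$ is a combination of $\beta_1,\ldots,\beta_l$ with all coefficients positive;
\item[(A2)] there is $C$ such that for all $Z\in\mathfrak s$, $J\in\mathcal J$ and $i\in J$,
\[\beta_i(Z)\geq-C\Big(\max_{J'\in\mathcal J}\phi_{J'}(Z)-\phi_J(Z)\Big).\]
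\end{itemize}

The next proposition is the key point. It shows that passing through a chain of different parabolic subgroups is never cheaper than the single excursions of Theorem \ref{excursion}.

\begin{prop}\label{family}
There is an admissible family such that, for every non-empty $J\in\mathcal J$,
\[\max_\Pi(\rho-\phi_J)\leq h_\infty-\rho(\alpha).\]
\end{prop}

We prove Theorem \ref{margulis} assuming this proposition.

\subsection*{Proof of Theorem \ref{margulis}}
{\it Case 1: the real rank is at least $2$.}
Take the family in Proposition \ref{family}. Let $T\in\mathfrak s$ have all $\beta_i(T)$ large, depending on $q$ and $Q$. Put $f_J(g)=\exp\phi_J(\eta(g)-T)$, and define
\[F(g\Gamma)=\sup\{f_J(g\gamma)\colon J\in\mathcal J,\ \gamma\in\Gamma\Xi^{-1}\}.\]
Write $x=g\xi\Gamma$ with $g\in\mathfrak S$ and $\xi\in\Xi$, and put $Y=\eta(g)$. Then $F(x)$ is the supremum of the terms $f_J(g\gamma)$ with $\gamma\in\xi\Gamma\Xi^{-1}$. This set contains the identity, so Lemma \ref{reduction} gives
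\[\max_Jf_J(g)\leq F(x)\leq C\max_Jf_J(g).\]
Hence $F$ is finite and proper, $F\geq1$, and $F$ is integrable by (A1). If $T$ is large, all terms with $J\neq\emptyset$ are less than $1$ on $Q$, so $F=1$ there. Left multiplication by $g'$ changes each term by a factor of at most $e^{C\dist(g',e)}$, so the same is true of $F$.

Consequently there is $R$, depending on $q$ but not on $T$, such that the supremum defining $F(a^qkx)$ involves only pairs $(J,\gamma)$ with
\begin{equation}\label{near}
f_J(g\gamma)\geq e^{-R}F(x).
\end{equation}
We claim that if $T$ is large, \eqref{near} implies $\gamma\in P_i$ for all $i\in J$. Suppose instead that $\gamma\notin P_i$ for some $i\in J$. By Lemma \ref{reduction},
\[\phi_J(Y-T)-c\beta_i(Y)+C\geq\max_{J'}\phi_{J'}(Y-T)-R.\]
Since $\beta_i(Y)\geq-c_0$, this gives both
\[\beta_i(Y)\leq C(R+1)\quad\text{and}\quad\max_{J'}\phi_{J'}(Y-T)-\phi_J(Y-T)\leq R+C.\]
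By (A2) we get $\beta_i(Y-T)\geq-C(R+1)$. Hence $\beta_i(T)\leq C(R+1)$, which is false for large $T$. This proves the claim.

If $\gamma\in\bigcap_{i\in J}P_i$, then by \eqref{norm} the function $g'\mapsto f_J(g'\gamma)$ is a constant multiple of $f_J$. So for each $J$ all relevant terms are multiples of one function, and
\[F(a^qkx)\leq1+F(x)\sum_{J\neq\emptyset}\frac{f_J(a^qkg)}{f_J(g)}\quad\text{for all }k\in K.\]
Let $k_0$ be the $K$-component of $g$. Then $H(a^qkg)=H(a^qkk_0)+H(g)$. So the integral over $K$ of the $J$-th quotient is $\varphi_{\rho-\phi_J}(a^q)$. By \eqref{sph} and Proposition \ref{family}, this is at most $Cq^Ce^{-\tau q}$.

\smallskip
\noindent{\it Case 2: the real rank is one.}
Here $\tau=\rho(\alpha)$. By \cite{GR70}, $X$ is the union of a compact set and finitely many disjoint cusps. Let $\mathcal V\subset Gv_1$ be the union of the $\Gamma$-orbits of vectors representing these cusps. There is $\epsilon_0>0$ such that for each $g$, at most one $w\in\mathcal V$ up to sign has $\|gw\|<\epsilon_0$. The set where $\min_w\|gw\|<t$ has measure $O(t)$ and relatively compact complement. Put
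\[F(g\Gamma)=\max\Big\{1,\ \epsilon\max_{w\in\mathcal V}\|gw\|^{-1/2}\Big\}.\]
For small $\epsilon$ we have $F=1$ on $Q$, and at most one term can exceed $1$ on the set $a^qKg$. Averaging multiplies this term by $\varphi_0(a^q)\leq Cq^Ce^{-\tau q}$. The other properties are immediate.
\qed

\subsection*{Proof of Proposition \ref{family}}
For $\lambda\in\mathfrak s^*$ put
\[\Theta(\lambda)=\max_\Pi(\rho-\rho_0+\lambda).\]
Each element of $W_{\mathbb Q}$ is induced by an element of $W$ normalizing $\mathfrak s$ \cite{BT65}. That element can be chosen to preserve the positive roots vanishing on $\mathfrak s$, and then it fixes their half sum $\rho-\rho_0$. So $\Theta$ is convex and $W_{\mathbb Q}$-invariant. By linear programming duality,
\[\Theta_*:=h_\infty-\rho(\alpha)=\max_{1\leq i\leq l}\min_{t\in\mathbb R}\Theta(\rho_0-t\varpi_i).\]
We must find an admissible family with $\Theta(\rho_0-\phi_J)\leq\Theta_*$ for all $J\neq\emptyset$.

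Write $\lambda\sim\lambda'$ if $\lambda\in W_{\mathbb Q}\lambda'$, and $\lambda\prec\lambda'$ if $\lambda\in\conv(W_{\mathbb Q}\lambda')$. The latter implies $\Theta(\lambda)\leq\Theta(\lambda')$. For dominant $\lambda,\lambda'$, it holds exactly when $\lambda'-\lambda$ is a non-negative combination of simple roots. Relations $\lambda\prec\lambda'$ with dominant right sides can be added.

Let $w_J$ be the longest element of the group generated by the reflections in $\beta_k$, $k\notin J$. Define $i^*$ by $\varpi_{i^*}=-w_\emptyset\varpi_i$. Applying $w_\emptyset w_{\{i\}}$ gives
\begin{equation}\label{symm}
\rho_0-t\varpi_i\sim\rho_0-(\kappa_i-t)\varpi_{i^*}.
\end{equation}
We distinguish three cases according to the rational root system.

\medskip
\noindent{\it Case 1: the root system is neither $A_l$ $(l\geq2)$ nor $E_6$.}
Let $\mathcal J$ consist of all subsets, and let $\phi_J=\rho_{P_J}$, where $P_J=\bigcap_{i\in J}P_i$. This choice is modeled on Arthur's truncation \cite{Art78}. Put $\rho^J=\rho_0-\phi_J$. It is half the sum of the positive roots spanned by $\beta_k$, $k\notin J$. Since $2\rho_0-\phi_J=\rho_0+\rho^J$, (A1) holds.

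To check (A2), fix $J$ and $Z$, and put $\Delta=\max_{J'}\phi_{J'}(Z)-\phi_J(Z)$. Let $\varpi_k^J$, $k\notin J$, be the fundamental weights of the subsystem spanned by $\beta_k$, $k\notin J$. For $i\in J$, let $\beta_i^J$ be the component of $\beta_i$ orthogonal to this subsystem. Then $\phi_{J\cup\{k\}}-\phi_J$ is a positive multiple of $\varpi_k^J$, and $\phi_J-\phi_{J\setminus\{i\}}$ is a positive multiple of $\beta_i^J$. Hence $\varpi_k^J(Z)\leq C\Delta$ and $\beta_i^J(Z)\geq-C\Delta$. Now (A2) follows from
\[\beta_i=\beta_i^J+\sum_{k\notin J}\langle\beta_i,\beta_k^\vee\rangle\varpi_k^J,\qquad\langle\beta_i,\beta_k^\vee\rangle\leq0.\]

For $i\in J$, write $\rho^{\{i\}}=\rho^J+\lambda$, where $\lambda$ is fixed by $w_J$. Then $w_Jw_{\{i\}}\rho^{\{i\}}=\rho^J-\lambda$, and so $\rho^J\prec\rho^{\{i\}}$. It therefore suffices to show $\Theta(\rho^{\{i\}})\leq\Theta_*$ for every $i$.

If $i=i^*$, then by \eqref{symm} the convex function $t\mapsto\Theta(\rho_0-t\varpi_i)$ is smallest at $t=\kappa_i/2$. Its value there is $\Theta(\rho^{\{i\}})$, as required.

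The only remaining indices are the two spin nodes of $D_l$ with $l=2k+1\geq5$. All multiplicities are then equal. Up to this common factor, in the usual coordinates,
\[\rho^{\{i\}}\sim(k,k,k-1,k-1,\ldots,1,1,0),\qquad\rho^{\{1\}}\sim(2k-1,2k-2,\ldots,1,0,0).\]
Each entry of the first vector is at most the corresponding entry of the second, except entry $2k$, which is larger by $1$. The first entry is smaller by $k-1\geq1$. Comparing partial sums gives $\rho^{\{i\}}\prec\rho^{\{1\}}$. Since $1^*=1$, this completes Case 1.

\medskip
In the two remaining cases the root system is simply laced and all multiplicities are equal. We rescale the $\varpi_i$ by a common factor so that $\rho_0=\sum\varpi_i$, and rescale the $\kappa_i$ accordingly. Let $\mathcal J$ consist of the empty set and the singletons, and let $\phi_{\{i\}}=\lambda_i\varpi_i$. Put $x_i=1/\lambda_i$. The family is admissible provided
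\begin{equation}\label{concave}
0<\lambda_i<\kappa_i\quad\text{and}\quad2x_i\geq\sum_{j\text{ adjacent to }i}x_j\quad\text{for all }i.
\end{equation}
Indeed, (A1) follows from $2\rho_0-\lambda_i\varpi_i=2(\rho_0-\rho_{P_i})+(\kappa_i-\lambda_i)\varpi_i$. For (A2), put $s=\max_J\phi_J(Z)\geq0$ and $\Delta=s-\phi_{\{i\}}(Z)$. Then $\varpi_j(Z)\leq sx_j$ for all $j$, and $\varpi_i(Z)=(s-\Delta)x_i$. Hence
\[2\varpi_i(Z)-\sum_{j\text{ adjacent to }i}\varpi_j(Z)\geq-2x_i\Delta,\]
and the left side is a positive multiple of $\beta_i(Z)$.

Let $p$ minimize $t\mapsto\Theta(\rho_0-t\varpi_1)$. It is enough to find $\lambda_i$ satisfying \eqref{concave} and
\begin{equation}\label{goal}
\rho_0-\lambda_i\varpi_i\prec\rho_0-p\varpi_1\quad\text{for all }i.
\end{equation}
Write $\rho_0-\mu_t$ for the dominant conjugate of $\rho_0-t\varpi_1$. The weight $\varpi_1$ is minuscule, so $\rho_0-t\varpi_1$ meets walls only at integers $t$. Thus $\mu_t$ is affine in $t$ between consecutive integers.

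\medskip
\noindent{\it Case 2: the root system is $A_{d-1}$.}
Here $\kappa_i=d$. Modulo constant vectors, $\rho_0=(d,d-1,\ldots,1)$, and $\varpi_i$ is the indicator of $\{1,\ldots,i\}$. Sorting coordinates gives $\mu_j=\varpi_j$ for $j=1,\ldots,d-1$. We also have $\mu_t=t\varpi_1$ for $t\leq1$, and $\mu_t=(d-t)\varpi_{d-1}$ for $t\geq d-1$. So we may take $p\in[1,d-1]$. Put
\[\lambda_i=\max\left\{\frac pi,\frac{d-p}{d-i}\right\}.\]
For integer $p$ these are the exponents used in \cite{KKLM17}. The sequence $x_i=\min\{i/p,(d-i)/(d-p)\}$ is concave and vanishes at $i=0$ and $i=d$. Also $\lambda_i\leq d-1$. So \eqref{concave} holds.

Both $\lambda_i$ and $\mu_p$ are affine in $p$ between consecutive integers. It therefore suffices to prove \eqref{goal} for integers $p$. By the symmetry of the diagram we may assume $i\leq p$. The vector
\[(\rho_0-\varpi_p)-(p\varpi_i-i\varpi_p)\]
is obtained from $\rho_0-\varpi_p$ by permuting its first $p$ coordinates cyclically. The point at fraction $1/i$ of the way from $\rho_0-\varpi_p$ to this vector is $\rho_0-(p/i)\varpi_i$. This proves \eqref{goal}.

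\medskip
\noindent{\it Case 3: the root system is $E_6$.}
We use Bourbaki's numbering: the nodes $1,3,4,5,6$ form a chain, and $2$ is attached to $4$. Then $(\kappa_1,\ldots,\kappa_6)=(12,11,9,7,9,12)$, and $i\mapsto i^*$ exchanges $1$ with $6$ and $3$ with $5$.

The table below is obtained by reflecting in simple roots with negative coordinate until the weight is dominant. It lists the weight $\mu$ for which $\rho_0-\mu$ is the dominant conjugate, and the coefficients of $\mu$ in the simple roots, up to the common scale.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|l|l}
\text{weight}&\mu&\text{coefficients}\\\hline
\rho_0-4\varpi_1&\varpi_2+\varpi_5&(\frac73,4,\frac{14}3,7,\frac{16}3,\frac83)\\
\rho_0-5\varpi_1&\varpi_4+\varpi_6&(\frac83,4,\frac{16}3,8,\frac{17}3,\frac{10}3)\\
\rho_0-6\varpi_1&\varpi_3+\varpi_5&(3,4,6,8,6,3)\\
\rho_0-4\varpi_2&\varpi_1+\varpi_4+\varpi_6&(4,5,7,10,7,4)\\
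\rho_0-3\varpi_3,\ \rho_0-2\varpi_4,\ \rho_0-3\varpi_5&\varpi_2+\varpi_3+\varpi_5&(4,6,8,11,8,4)
\end{array}
\]
By \eqref{symm}, $\mu_{12-t}$ is the image of $\mu_t$ under the diagram automorphism. The first two rows show that $\rho_0-5\varpi_1\prec\rho_0-t\varpi_1$ for $t\in[4,5]$. Symmetrically, $\rho_0-7\varpi_1\prec\rho_0-t\varpi_1$ for $t\in[7,8]$. By convexity we may take $p\in[5,7]$.

The coefficients of $\mu_p$ are then bounded by those in each of the last two rows, and these two rows are invariant under the diagram automorphism. By \eqref{symm} and convexity, \eqref{goal} holds whenever
\[\lambda_1=p,\quad\lambda_6=12-p,\quad\lambda_2\in[4,7],\quad\lambda_3,\lambda_5\in[3,6],\quad\lambda_4\in[2,5].\]
Choose
\[x_1=\frac1p,\quad x_6=\frac1{12-p},\quad x_4=\frac25,\quad x_2=\frac15,\quad x_3=\frac{x_1+x_4}2,\quad x_5=\frac{x_6+x_4}2.\]
Then $x_3,x_5\in[\frac{19}{70},\frac3{10}]$, so all $\lambda_i$ are in the required ranges. The second condition in \eqref{concave} holds with equality at the nodes $2$, $3$ and $5$. At the nodes $1$ and $6$ it reads $3x_1\geq x_4$ and $3x_6\geq x_4$, which hold because $x_1,x_6\geq1/7$. At the node $4$ it reads $x_4\geq x_1+x_6$, which holds because $x_1+x_6\leq12/35$. This completes the proof.
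\qed

\subsection*{Proof of Proposition \ref{examples}}
Part (a) is immediate from \eqref{hinf}, and it implies (b) and (c) in real rank one.

For (b), Case 1 above gives $\Theta_*=\max_i\max_{w\in W}(\rho-\rho_{P_i})(w\alpha)$. Maximizing first over the Weyl group of the Levi subgroup of $P_i$ turns $(\rho-\rho_{P_i})(w\alpha)$ into half the sum of $|\beta(w\alpha)|$ over the positive roots of that subgroup. The same half sum over all positive roots equals $\rho(\alpha)$. Since $\tau=\rho(\alpha)-\Theta_*$, the formula follows.

For (c), we have $\rho_0=\rho$, and \eqref{goal} shows that $\Theta_*=\Theta(\rho-p\varpi_1)=(\rho-\mu_p)(\alpha)$. Therefore
\[\tau=\max_t\mu_t(\alpha)=\max_j(\alpha_1+\cdots+\alpha_j)=\sum_i\max\{\alpha_i,0\}.\]
\qed

\end{document}
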